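\documentclass[a4paper,12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Observation,sibling=theorem]{observation}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\declaretheorem[name=Problem,sibling=theorem]{problem}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Settle}{\textsc{Settle}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}

\title{Almost-linear distance query reconstruction for graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

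\begin{document}
\maketitle

\begin{abstract}
A connected $n$-vertex graph of maximum degree $\Delta$ is hidden, and we may ask for the distance between any two of its vertices. How many queries does it take to find all of its edges?

Firstly, we give a deterministic algorithm that uses $n^{1+O(1/\log\log n)}$ queries for every fixed $\Delta$, and $n^{1+o(1)}$ queries whenever $\Delta=n^{o(1)}$. Both the exponent $1$ and this range of $\Delta$ are optimal. The best previous bound was $n^{4/3+o(1)}$, achieved by a randomised algorithm.

Secondly, we show that randomised algorithms need $n(\log n)^{\Omega(\log\Delta)}$ queries. The best previous lower bound for fixed $\Delta$ was $\Omega(n\log n)$. In particular, there is no constant $C$ such that $O_\Delta(n\log^C n)$ queries suffice for every $\Delta$.
\end{abstract}

\section{Introduction}

In the distance query model \cite{Bee06}, an algorithm knows the vertex set $V$ of a hidden connected graph $G$ and asks an oracle for distances $d_G(u,v)$. Each query may depend on the earlier answers. The algorithm has \emph{reconstructed} $G$ within a class once no other graph of the class fits the answers. Its \emph{query complexity} is the number of queries it makes on the worst graph of the class, taken in expectation if the algorithm is randomised. Computation between queries is free.

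Without a bound on the degrees, $\Omega(n^2)$ queries are needed even for $n$-vertex trees \cite{RS07}. We therefore consider the class of all connected $n$-vertex graphs of maximum degree at most $\Delta$. Kannan, Mathieu and Zhou \cite{MZ13,KMZ18} gave a randomised algorithm for this class with $\tilde O_\Delta(n^{3/2})$ queries, where $\tilde O$ hides a power of $\log n$, and asked whether $\tilde O_\Delta(n)$ is possible. Bastide and Groenland \cite{BG25} proved a lower bound of $\Omega(\Delta n\log_\Delta n)$, matched it for trees, and posed the same question as their main open problem. Recently, Buraczewski and Gawrychowski \cite{BuG26} lowered the randomised upper bound to $n^{4/3}(\Delta\log n)^{O(\log\log n)}$ and suggested that $n^{1+o(1)}$ might be achievable. For deterministic algorithms, even $\tilde O_\Delta(n^{3/2})$ was open \cite{KN26}.

Our first result determines the exponent.

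\begin{restatable}{theorem}{upperbound}\label{thm:upper}
There is an absolute constant $C$ such that, for all $2\leq\Delta\leq\sqrt n$, a deterministic algorithm reconstructs connected $n$-vertex graphs of maximum degree at most $\Delta$ using at most $n^{1+C/\log\log_\Delta n}$ queries.
\end{restatable}

This covers every degree bound for which an almost-linear number of queries is possible.

\begin{corollary}\label{cor:range}
Let $2\leq\Delta=\Delta(n)<n$. Connected $n$-vertex graphs of maximum degree at most $\Delta$ can be reconstructed with $n^{1+o(1)}$ queries if and only if $\Delta=n^{o(1)}$. This holds for both deterministic and randomised algorithms.
\end{corollary}

Our second result shows that general graphs are harder than trees by an arbitrarily large power of $\log n$.

\begin{restatable}{theorem}{lowerbound}\label{thm:lower}
For every sufficiently large $\Delta$ and every $n\geq n_0(\Delta)$, any randomised algorithm needs at least $n(\log n)^{(\log\Delta)/2000}$ queries to reconstruct connected $n$-vertex graphs of maximum degree at most $\Delta$.
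\end{restatable}

The question of \cite{KMZ18,BG25} therefore has a negative answer when only the multiplicative constant in $\tilde O_\Delta(n)$ may depend on $\Delta$. We do not decide the weaker version in which the power of the logarithm may also depend on $\Delta$. Our results concern queries only: unlike that of \cite{BuG26}, our algorithm does not run in polynomial time.

\paragraph{Previous algorithms and new ideas}
Quasi-linear bounds were known for special classes, including chordal and outerplanar graphs \cite{KMZ18}, random regular graphs \cite{MZ23}, graphs without long induced cycles \cite{BG25} and graphs of bounded treelength \cite{BG24,KN26}. For general graphs, \cite{KMZ18} covers the edges by Voronoi cells whose centres are chosen by a method of Thorup and Zwick \cite{TZ01}. Splitting the cells recursively verifies a \emph{given} graph with $n^{1+o(1)}$ queries \cite{KMZ18}. Buraczewski and Gawrychowski \cite{BuG26} brought this recursion to reconstruction. The difficulty is that good centres for a cell may lie far outside it, and finding them, along with the vertices around them, is expensive.

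We keep this recursion and add three ingredients. First, we choose the centres from \emph{predicted} distances. As in the halving algorithm from learning theory \cite{Lit88}, a wrong prediction eliminates half of the remaining graphs, so few can occur. Second, we reconstruct layer by layer from a root, as in \cite{BG25}, and add to the distance from each centre a weight slightly smaller than its depth. A centre then either lies in the reconstructed part, in which case its cell is small, or lies near the boundary of that part, in which case its cell has small diameter close to the boundary. Third, we deal with the cells of small diameter by starting afresh from new roots at a much smaller scale. The gap between the two scales leaves room for a ball-growing argument (compare \cite{Awe85}), which pays for the new roots.

\paragraph{Lower bound technique}
We construct one graph with many non-edges, few of which can be ruled out by any single query. Distances from a vertex $w$ are affected by a new edge $xy$ only if $w$ is at least two steps closer to one end than to the other. We take the non-edges from the steps of an auxiliary random walk, and build a graph in which no vertex is likely to get two steps closer during one step of the walk. The walk is a product of $\Theta(\log\log n)$ factors built from matrix groups of large girth. Each factor doubles the scale of the construction and improves the bound by a factor $\Delta^{\Omega(1)}$.

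\paragraph{Roadmap}
Section~\ref{sec:prel} contains notation and standard tools. We prove Theorem~\ref{thm:upper} and Corollary~\ref{cor:range} in Section~\ref{sec:alg}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lb}. These two sections are independent. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prel}

Graphs are simple, undirected and connected, and logarithms are in base $2$ unless indicated. We write $d_H$ for the distance in a graph $H$ and $d=d_G$ for the distance in the hidden graph. Let $B(v,\rho)=\{u\in V: d(u,v)\leq\rho\}$. At most $\Delta^\rho$ vertices are at distance exactly $\rho$ from $v$, so $|B(v,\rho)|\leq\Delta^{\rho+1}$. We put $L=\lceil\log n\rceil$.

\paragraph{Consistent graphs}
At any moment, $\cC$ denotes the set of connected graphs on $V$ of maximum degree at most $\Delta$ that fit all answers so far. It always contains $G$, and initially $|\cC|\leq n^{\Delta n}$. We use the following terms.
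\begin{itemize}
\item A pair $xy$ is a \emph{candidate} if it is an edge of some graph in $\cC$.
\item A vertex is \emph{settled} if it has the same neighbourhood in all graphs of $\cC$.
\item The ball $B(r,\rho)$ is \emph{known} if, for each $v\in V$, the value $\min\{d_H(r,v),\rho+1\}$ is the same for all $H\in\cC$.
\end{itemize}
As $\cC$ shrinks, candidates can only disappear, settled vertices stay settled and known balls stay known. Every edge of $G$ is a candidate, and every candidate with a settled end is an edge of $G$.

\begin{observation}\label{obs}
The following hold at any moment.
\begin{enumerate}
\item[(i)] If $xy$ is a candidate and $(w,x)$ and $(w,y)$ have been queried, then $|d(w,x)-d(w,y)|\leq1$.
\item[(ii)] If $B(r,\rho)$ is known, then every candidate with an end in $B(r,\rho-1)$ has both ends in $B(r,\rho)$.
\item[(iii)] If all vertices of $B(r,\rho-1)$ are settled, then $B(r,\rho)$ is known.
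\item[(iv)] If $B(r,\rho)$ is known and $r$ has been queried against every vertex that forms a candidate with a vertex of $B(r,\rho)$, then $B(r,\rho+1)$ is known.
\end{enumerate}
\end{observation}
\begin{proof}
For (i) and (ii), use the triangle inequality in a graph of $\cC$ that contains the candidate. For (iii), a breadth-first search to depth $\rho$ runs identically in all graphs of $\cC$. For (iv), if $d_H(r,v)=\rho+1$ for some $H\in\cC$, then $v$ has a neighbour of $H$ in $B(r,\rho)$, so $(r,v)$ has been queried.
\end{proof}

\paragraph{Choosing centres}
The next lemma is due to Thorup and Zwick \cite{TZ01}. We include the proof because we apply it to functions that need not be metrics.

\begin{lemma}\label{lem:centres}
Let $Z,W\subseteq V$ be non-empty, let $r\in Z$, let $f:Z\times W\to\mathbb R$ and let $s\geq1$ be an integer. There is a set $A\subseteq Z$ with $r\in A$ and $|A|\leq3sL$ such that, for every $w\in Z$, at most $|W|/s$ elements $x\in W$ satisfy $f(w,x)<\min_{a\in A}f(a,x)$.
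\end{lemma}
\begin{proof}
Start with $A=\{r\}$, and let $U$ be the set of $w\in Z$ that violate the conclusion. Enlarging $A$ creates no new violations. If $U\neq\emptyset$, draw $w,a_1,\dots,a_{2s}$ independently and uniformly from $U$, and add $a_1,\dots,a_{2s}$ to $A$. By symmetry, for each $x$ the probability that $f(w,x)<\min_j f(a_j,x)$ is at most $1/(2s+1)$. By Markov's inequality, $w$ still violates the conclusion with probability less than $1/2$. So for some choice of the $a_j$, fewer than $|U|/2$ violations remain. After at most $L$ such rounds there are none.
\end{proof}

\paragraph{Concentration}
We use Hoeffding's inequality \cite{Hoe63}: the average of $m$ independent identically distributed $\{0,1\}$-valued variables differs from its expectation by more than $\xi$ with probability at most $2e^{-2\xi^2m}$.

\section{Almost-linear algorithm for distance reconstruction}\label{sec:alg}

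Let $t=\lfloor\frac1{15}\log\log_\Delta n\rfloor$. If $t=0$, then querying all pairs proves Theorem~\ref{thm:upper}, so assume $t\geq1$. Put
\[
\ell=32^t\qquad\text{and}\qquad s=2\Delta^\ell\lceil n^{1/\ell}\rceil .
\]
Then $\ell^3\leq\log_\Delta n$. Hence $\Delta^{\ell^2}\leq n^{1/\ell}$ and $\ell^2\log(6L)=O(\log n)$. It follows that
\begin{equation}\label{eq:small}
\ell,\quad L,\quad s\quad\text{and}\quad(6L\Delta^\ell)^\ell\quad\text{are all at most }n^{O(1/\ell)}.
\end{equation}
All implicit constants in this section are absolute. All choices are made according to a fixed order, so that the algorithm is deterministic.

\subsection{Checking predictions}

The \emph{prediction} $p(w,x)$ is a most frequent value of $d_H(w,x)$ over $H\in\cC$. A wrong prediction at least halves $|\cC|$. We need to test a large batch of predictions so that, if we give up on the batch, $\cC$ has shrunk enough to pay for the queries spent.

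\begin{lemma}\label{lem:check}
Let $Y,W\subseteq V$ be non-empty, and fix the current predictions. Call $x\in W$ \emph{mispredicted} if $d(w,x)\neq p(w,x)$ for some $w\in Y$. There is a deterministic procedure, called a \emph{check}, which ends in one of two ways.
\begin{itemize}
\item It \emph{succeeds}: using at most $3|Y||W|$ queries it has queried all of $Y\times W$, and at most $|W|/s$ vertices of $W$ are mispredicted.
\item It \emph{fails}: for some real $\gamma\geq1$, it has divided $|\cC|$ by $2^\gamma$ using at most $96\gamma s^2L^2|Y|$ queries.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cC_0$ be the initial value of $\cC$, let $J=\lceil\log|W|\rceil\leq L$ and let $\delta=1/(s(L+1))$. For $H\in\cC_0$ and a sequence $S$ of vertices of $W$, let $\beta(H,S)$ be the fraction of entries of $S$ that would be mispredicted if $H$ were the hidden graph. Say that $S$ \emph{misleads} $H$ if $|\beta(H,S)-\beta(H,W)|>\delta/2$.

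By Hoeffding's inequality, a uniformly random sequence of length $2^j$ misleads a fixed $H$ with probability at most $2e^{-\delta^22^j/2}$. By averaging, for each $0\leq j<J$ we can choose a sequence $S_j$ of length $2^j$ that misleads at most this fraction of $\cC_0$. Let $S_J=W$, which misleads no graph.

For $j=0,1,\dots,J$ in turn, query $Y\times S_j$, and stop with failure if $\beta(G,S_j)>(j+1)\delta$. If this never happens, then $\beta(G,W)\leq(J+1)\delta\leq1/s$. The number of queries is then at most $(2^J-1+|W|)|Y|\leq3|Y||W|$, and the check succeeds.

Suppose that we stop at step $j$, and write $|\cC|=2^{-\gamma}|\cC_0|$. We have seen a wrong prediction, so $\gamma\geq1$. If $j\geq1$, then every $H\in\cC$ satisfies $\beta(H,S_j)-\beta(H,S_{j-1})>\delta$, and so is misled by $S_j$ or by $S_{j-1}$. Hence $2^{-\gamma}\leq4e^{-\delta^22^j/4}$, which gives
\[
2^j\leq4(\gamma+2)/\delta^2\leq12\gamma/\delta^2 .
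\]
The last bound also holds for $j=0$. We made at most $2^{j+1}|Y|\leq96\gamma s^2L^2|Y|$ queries.
\end{proof}

All our checks will have $|Y|\leq6sL\Delta^\ell$. Over the whole algorithm, the values $\gamma$ sum to at most $\Delta n\log n$. By \eqref{eq:small},
\begin{equation}\label{eq:failed}
\text{all failed checks together use at most }n^{1+O(1/\ell)}\text{ queries.}
\end{equation}
We leave these queries out of the counts below and add them at the end.

\subsection{Ruling out long candidates}

Suppose that the first $i$ layers around a root are settled. The next lemma ensures that candidates in the following layers join vertices whose distance is much smaller than $i$.

\begin{lemma}\label{lem:short}
Let $r\in V$ and let $0\leq i\leq\rho$ be integers. Suppose that $B(r,\rho)$ is known and that all vertices of $B(r,i-1)$ are settled. Using at most $n^{O(1/\ell)}|B(r,\rho)|$ queries, we can ensure that every candidate $xy$ with $x\in B(r,\rho-1)$ is an edge of $G$ or satisfies
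\begin{equation}\label{eq:short}
d(x,y)\leq2\big(d(r,x)-i\big)+\frac{4i}{\ell}+2\ell+1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $W_0=B(r,\rho)\setminus B(r,i-1)$. By Observation~\ref{obs}(ii), a candidate as in the statement is an edge of $G$ or has both ends in $W_0$. Let $Z=B(r,i)$. For $w\in Z$ and $x\in W_0$, define
\[
g(w,x)=d(w,x)+\Big(1-\frac2\ell\Big)d(r,w).
\]
The second term is known without further queries. Call $a\in Z$ \emph{deep} if $d(r,a)\leq i-\ell$. For deep $a$, the set $S(a)=\{w:d(a,w)=\ell\}$ is contained in $Z$, and we know it by Observation~\ref{obs}(iii).

We \emph{split} a set $W\subseteq W_0$ with $|W|\geq2$ as follows. Using the current predictions, apply Lemma~\ref{lem:centres} to $f(w,x)=p(w,x)+(1-2/\ell)d(r,w)$. This gives a set $A\ni r$. Let $Y$ be the union of $A$ and the sets $S(a)$ for deep $a\in A$, so that $|Y|\leq6sL\Delta^\ell$. Run the check of Lemma~\ref{lem:check} on $Y$ and $W$. If it fails, start again with new predictions; by Lemma~\ref{lem:check} this happens only finitely often. Once a check succeeds, write $g(A,x)=\min_{a\in A}g(a,x)$ and form the \emph{cells}
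\[
W_a=\{x\in W: g(a,x)\leq g(A,x)+1\}\qquad(a\in A).
\]

\begin{claim}\label{cl:deep}
If $a\in A$ is deep, then $|W_a|\leq2\Delta^\ell|W|/s$.
\end{claim}
\begin{proof}
Let $x\in W_a$. Since $d(r,x)\geq i$, we have $d(a,x)\geq\ell$. So some $w\in S(a)$ lies on a shortest path from $a$ to $x$, and
\[
g(w,x)\leq d(a,x)-\ell+\Big(1-\frac2\ell\Big)\big(d(r,a)+\ell\big)=g(a,x)-2<g(A,x).
\]
If $x$ is not mispredicted, then this says that $f(w,x)<\min_{a'\in A}f(a',x)$. For each $w\in S(a)$, at most $|W|/s$ vertices $x$ satisfy this inequality. At most $|W|/s$ vertices are mispredicted, and $|S(a)|\leq\Delta^\ell$, so the claim follows.
\end{proof}

\begin{claim}\label{cl:shallow}
After the split, every candidate $xy$ with $x,y\in W$ satisfies \eqref{eq:short} or has both ends in $W_a$ for some deep $a\in A$.
\end{claim}
\begin{proof}
Choose $a\in A$ and $z\in\{x,y\}$ minimising $g(a,z)$. By Observation~\ref{obs}(i), $|d(a,x)-d(a,y)|\leq1$, so both $x$ and $y$ lie in $W_a$. Suppose that $a$ is not deep, so that $i-\ell+1\leq d(r,a)\leq i$. Since $r\in A$, we have $g(a,x)\leq g(r,x)+1=d(r,x)+1$. Therefore
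\[
d(a,x)\leq d(r,x)+1-d(r,a)+\frac2\ell\,d(r,a)\leq d(r,x)-i+\ell+\frac{2i}\ell .
\]
Now \eqref{eq:short} follows from $d(x,y)\leq d(a,x)+d(a,y)\leq2d(a,x)+1$.
\end{proof}

We split $W_0$, and then recursively split the cells of all deep centres, stopping at sets with fewer than two vertices. By Claim~\ref{cl:deep} and the choice of $s$, sets at depth $j$ of this recursion have size at most $n^{1-j/\ell}$. So no set at depth $\ell$ is split. By Claim~\ref{cl:shallow}, every pair in $W_0$ that is still a candidate at the end satisfies \eqref{eq:short}.

Since $|A|\leq3sL$, the cells of the deep centres in a split of $W$ have total size at most $6L\Delta^\ell|W|$. The sets at depth $j$ thus have total size at most $(6L\Delta^\ell)^j|W_0|$. Splitting $W$ takes at most $18sL\Delta^\ell|W|$ queries, so the total is at most $n^{O(1/\ell)}|W_0|$ by \eqref{eq:small}.
\end{proof}

\subsection{Reconstructing ball by ball}

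\upperbound*

\begin{proof}
We define a recursive procedure $\Settle(r,\rho)$, where $\rho$ is a power of two. It requires that $B(r,2\rho)$ is known, and it settles all vertices of $B(r,\rho)$. The algorithm picks a vertex $r$, queries it against all other vertices and calls $\Settle(r,2^L)$. Afterwards every vertex is settled, so $\cC=\{G\}$.

If $\rho<\ell^2$, the procedure queries all pairs in $B(r,2\rho)$. This settles $B(r,\rho)$ by Observation~\ref{obs}(ii), and takes at most $\Delta^{2\ell^2}|B(r,2\rho)|$ queries.

Otherwise, let $\sigma=2\rho/\ell$. This is a power of two and $\sigma\geq2\ell$. For $i=0,\sigma,2\sigma,\dots,\rho$ in turn, the procedure does the following, starting with all vertices of $B(r,i-1)$ settled.
\begin{enumerate}
\item Apply Lemma~\ref{lem:short} to $r$, $i$ and the ball $B(r,2\rho)$.
\item While some vertex $x\in B(r,i+\sigma-1)$ is not settled, run the search described below from $x$ to find a radius $h$, and call $\Settle(x,h)$.
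\end{enumerate}

The \emph{search} from $x$ has steps $j=0,1,2,\dots$. In step $j$, we query $x$ against each vertex that forms a candidate with a vertex of $B(x,j)$, omitting those already queried in this search. By Observation~\ref{obs}(iv), $B(x,j+1)$ is then known. Let $Q_h$ consist of $x$ and the vertices queried in the first $2h$ steps, so that $B(x,2h)\subseteq Q_h$. We stop after $2h$ steps, for the first
\[
h\in\{\sigma,\ 32\sigma,\ \dots,\ 32^{t-1}\sigma\}
\]
that satisfies
\begin{equation}\label{eq:stop}
|Q_h|\leq n^{1/t}\,|B(x,h/2)| .
\end{equation}
All these values of $h$ are powers of two, and the largest is $\rho/16$.

\begin{claim}\label{cl:stop}
One of these $t$ values of $h$ satisfies \eqref{eq:stop}.
\end{claim}
\begin{proof}
Fix such an $h$. Let $z\in B(x,2h-1)$ and let $zy$ be a candidate. Then $d(r,z)\leq i+\sigma+2h\leq i+3h\leq2\rho-1$. So Lemma~\ref{lem:short} applies to $zy$ and gives
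\[
d(z,y)\leq6h+2\sigma+2\ell+1\leq10h .
\]
Hence $Q_h\subseteq B(x,16h)$. If \eqref{eq:stop} fails, then $|B(x,32h/2)|>n^{1/t}|B(x,h/2)|$. If it failed for all $t$ values, then $B(x,\rho)$ would have more than $n$ vertices.
\end{proof}

When $\Settle(x,h)$ is called, $B(x,2h)$ is known and $h<\rho$. By induction on the radius, the call settles $B(x,h)$, and in particular $x$. So step~2 terminates with all of $B(r,i+\sigma-1)$ settled, and the procedure is correct. To count the queries we need one more claim.

\begin{claim}\label{cl:disjoint}
For each $h$, the balls $B(x,h/2)$, taken over all calls $\Settle(x,h)$ made by the algorithm, are pairwise disjoint.
\end{claim}
\begin{proof}
Radii strictly decrease along the recursion, so two calls $\Settle(x,h)$ and $\Settle(x',h)$ are not nested. Say the first ends before $x'$ is chosen. At that moment $B(x,h)$ is settled and $x'$ is not, so $d(x,x')>h$.
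\end{proof}

Charge to a call $\Settle(x,h)$ the search that precedes it, together with its own queries in the base case or in step~1. Step~1 is run $\ell/2+1$ times. For every call except the first, Lemma~\ref{lem:short}, \eqref{eq:small} and \eqref{eq:stop} bound the charge by
\[
|Q_h|+n^{O(1/\ell)}|B(x,2h)|\leq n^{1/t+O(1/\ell)}|B(x,h/2)| .
\]
The first call and the $n-1$ initial queries cost at most $n^{1+O(1/\ell)}$. There are at most $L+1$ possible radii. By Claim~\ref{cl:disjoint} and \eqref{eq:failed}, the whole algorithm uses at most $n^{1+1/t+O(1/\ell)}$ queries. The theorem follows since $\ell\geq t\geq\frac1{30}\log\log_\Delta n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
If $\Delta=n^{o(1)}$, then $\log_\Delta n\to\infty$ and Theorem~\ref{thm:upper} applies. For the converse, we use the argument of \cite{RS07}. Let $\Delta\geq4$, and form an $n$-vertex tree by attaching $\Delta-2$ leaves to each of $\lfloor n/(\Delta-1)\rfloor$ vertices of a path. Adding an edge between two leaves attached to the same vertex changes no distance except their own. So every algorithm queries all $\Omega(\Delta n)$ such pairs on this tree.
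\end{proof}

\section{Lower bound for randomised reconstruction}\label{sec:lb}

A \emph{symmetric walk} on a finite set is a Markov chain in which a step from $y$ to $x$ has the same probability as a step from $x$ to $y$. We call $x$ and $y$ \emph{linked} if this probability is positive. Throughout this section, $b\geq4$ is a power of two.

\subsection{A walk with pieces that are hard to enter}

The following walk is of lamplighter type. The bound on the girth uses the idea of Margulis \cite{Mar82} of reducing a free group of matrices.

\begin{lemma}\label{lem:walk}
For every integer $k\geq1$, there are a $b$-regular graph $\Gamma$ of girth at least $4k+2$, a set $\Lambda$ of at most $b^{60k^2}$ points, each with a \emph{position} in $\Gamma$, a symmetric walk on $\Lambda$, and at most $b^{30k}$ non-empty \emph{pieces} $P\subseteq\Lambda$, each with a \emph{centre} in $\Gamma$, with the following properties. Here the \emph{level} of $x$ in $P$ is the distance from the position of $x$ to the centre of $P$.
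\begin{enumerate}
\item[(a)] A step moves the position to a uniformly random neighbour in $\Gamma$.
\item[(b)] The points of a piece have level at most $k$. Every point lies in at most $b^{k+1}$ pieces, and has level $0$ in one of them.
\item[(c)] If $x\in P$ has level less than $k$, then every point linked to $x$ lies in $P$.
\item[(d)] If $y\notin P$, then a step from $y$ lands in $P$ with probability at most $b^{-3k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\FF\supseteq\FF_b$ be the field with $b^{3k}$ elements. It has characteristic $2$. For $a\in\FF_b$, consider the matrix over $\FF_b[\tau]$ given by
\[
M_a=I+\tau\,u_av_a,\qquad\text{where }u_a=\begin{pmatrix}1\\a\end{pmatrix}\text{ and }v_a=\begin{pmatrix}a&1\end{pmatrix}.
\]
We have $v_au_{a'}=a+a'$, which is zero exactly when $a=a'$. Hence $M_a^2=I$. Moreover, if consecutive terms of $a_1,\dots,a_j$ are distinct, then $M_{a_1}\cdots M_{a_j}$ has degree exactly $j$ in $\tau$: its leading coefficient is a non-zero multiple of $u_{a_1}v_{a_j}$.

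Let $m=4k+2$. Let $\Gamma$ be the Cayley graph of the group generated by the $M_a$ modulo $\tau^m$, with $g$ adjacent to $gM_a$, and write $\dist$ for its distance. By the above, $\Gamma$ is $b$-regular and has girth at least $m$, and
\begin{equation}\label{eq:degree}
g_0^{-1}g\text{ has degree exactly }\dist(g_0,g)\text{ whenever }\dist(g_0,g)<m.
\end{equation}
It has at most $b^{4m}\leq b^{24k}$ vertices.

Let $\Lambda$ consist of the pairs $(g,z)$ with $g\in V(\Gamma)$ and $z\in(\FF[\tau]/(\tau^m))^2$, the position being $g$. Then $|\Lambda|\leq b^{24k+6km}\leq b^{60k^2}$. To step from $(g,z)$, choose $a\in\FF_b$ and $c,c'\in\FF^2$ independently and uniformly, and move to
\[
(g',\ z+gc+g'c'),\qquad\text{where }g'=gM_a .
\]
The choices $(a,c',c)$ reverse this step, so the walk is symmetric, and (a) holds.

For $g_0\in V(\Gamma)$, let $\pi_{g_0}(z)\in\FF^2$ be the coefficient of $\tau^{k+1}$ in $g_0^{-1}z$. For each $g_0$ and each $v\in\FF^2$ we take the piece
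\[
P=\{(g,z):\dist(g_0,g)\leq k\text{ and }\pi_{g_0}(z)=v\}
\]
with centre $g_0$. There are at most $b^{24k}b^{6k}$ pieces. A point lies in exactly one piece for each centre within distance $k$ of its position, which gives (b).

By \eqref{eq:degree}, $\pi_{g_0}(gc)=0$ for all $c\in\FF^2$ if $\dist(g_0,g)\leq k$. So a step between two positions within distance $k$ of $g_0$ preserves $\pi_{g_0}(z)$. This proves (c). It also shows that a point $y=(g,z)\notin P$ can step into $P$ only if $\dist(g_0,g)=k+1$. In that case $c\mapsto\pi_{g_0}(gc)$ is a non-zero linear map, again by \eqref{eq:degree}. Given $a$ and $c'$, the new value of $\pi_{g_0}$ therefore equals $v$ with probability at most $1/|\FF|$. This proves (d).
\end{proof}

\subsection{A graph in which no vertex detects the walk}

Let $T\geq1$ be an integer and put
\[
k_i=2^{i+1}T\quad(1\leq i\leq T),\qquad K=k_1+\dots+k_T,\qquad\varepsilon=(4/b)^{T/2}.
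\]
Let $\Lambda_i$ be given by Lemma~\ref{lem:walk} with $k=k_i$, and let $X=\Lambda_1\times\dots\times\Lambda_T$. A step in $X$ is an independent step in every coordinate; this is a symmetric walk. A \emph{box} is a product $P=P_1\times\dots\times P_T$ of pieces. For $x\in P$, the \emph{rank} $\rk_P(x)$ is the sum of the levels of the $x_i$ in the $P_i$, and the \emph{height} $\hgt_P(x)$ is their maximum. We use $\dist$ for distances between positions, and put $\Sigma(x,x')=\sum_i\dist(x_i,x'_i)$.

\begin{lemma}\label{lem:rare}
Fix $y,x^0\in X$, and fix positions $g_i$ with $\dist(g_i,y_i)\leq2k_i$ for all $i$. Let $x$ be a step from $y$. Each of the following events has probability at most $\varepsilon$.
\begin{enumerate}
\item[(R1)] For some $i$, some piece of $\Lambda_i$ contains $x^0_i$ and $x_i$ but not $y_i$.
\item[(R2)] $\sum_i\dist(g_i,x_i)\leq\sum_i\dist(g_i,y_i)$.
\item[(R3)] $x=x^0$.
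\end{enumerate}
\end{lemma}
\begin{proof}
By (b) and (d), event (R1) has probability at most $\sum_ib^{k_i+1-3k_i}\leq Tb^{-4T}\leq\varepsilon$. By (a) and the girth, the $i$th distance in (R2) increases by one with probability at least $1-1/b$, and it never decreases by more than one. So (R2) requires at least $T/2$ coordinates that fail to increase, which has probability at most $2^Tb^{-T/2}=\varepsilon$. By (a), event (R3) has probability at most $b^{-T}\leq\varepsilon$.
\end{proof}

The next lemma is the core of the lower bound.

\begin{lemma}\label{lem:core}
There is a connected graph $H$ of maximum degree at most $b^{120}+1$, with distinct vertices $o_x$ $(x\in X)$ of degree $2$, such that for all $w\in V(H)$ and $y\in X$, a step $x$ from $y$ satisfies
\[
\mathbb P\big[d_H(w,o_x)\leq d_H(w,o_y)-2\big]\leq6\varepsilon .
\]
Moreover, $\log|V(H)|$ and the diameter of $H$ are $O_b(k_T^4)$.
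\end{lemma}
\begin{proof}
The graph $H$ consists of disjoint trees joined by long paths. In a rooted tree, we count a vertex as being below itself.

\emph{The top tree $\cT$.} Start with a root $u(\,)$. For $i=1,\dots,T$, hang from each vertex $u(P_1,\dots,P_{i-1})$ a tree with at most $b^{120}$ children per vertex and all leaves at depth $k_i/4$. Its leaves are the vertices $u(P_1,\dots,P_i)$, one for each piece $P_i$ of $\Lambda_i$. This is possible as there are at most $b^{30k_i}$ pieces. We now have a vertex $u(P)$ for every box $P$.

From $u(P)$, hang a binary tree in which each vertex $u$ carries a non-empty set $S(u)\subseteq P$, starting with $S(u(P))=P$. Let $S=S(u)$, and let $S^*$ be the set of points of largest rank in $S$.
\begin{itemize}
\item If $|S|=1$, then $u$ has one child, carrying $S$.
\item If $|S^*|=1<|S|$, then $u$ has two children, carrying $S^*$ and $S\setminus S^*$.
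\item Otherwise, split $S^*$ into two parts as evenly as possible. Then $u$ has two children, each carrying one part together with $S\setminus S^*$.
\end{itemize}
We stop after $(K+1)(\lceil\log|X|\rceil+1)$ generations. As there are at most $K+1$ ranks, all sets are then singletons. The \emph{label} of a leaf is the point it carries, and $S(u)$ is the set of labels below $u$. By induction,
\begin{equation}\label{eq:closed}
\text{if $|S(u)|\geq2$, $x\in S(u)$, $y\in P$ and $\rk_P(y)<\rk_P(x)$, then $y\in S(u)$.}
\end{equation}
For a leaf $\lambda$ below $u(P)$ with label $x$, we put $\hgt(\lambda)=\hgt_P(x)$. All leaves of $\cT$ have the same depth $D$. By (b), every point of $X$ is the label of some leaf.

\emph{The bottom trees.} Let $p$ be the least integer with $2^p\geq|V(\cT)|+|X|$. For each $x\in X$, take a complete binary tree $\cB_x$ of depth $p$ with root $o_x$.

\emph{The long paths.} Put $a=2p+1$ and $R=10(D+k_T+a(2K+1))$. We add internally disjoint paths of two kinds, using each leaf of each $\cB_x$ at most once.
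\begin{itemize}
\item For each leaf $\lambda$ of $\cT$, with label $x$, a \emph{down path} of length $R+\hgt(\lambda)$ joins $\lambda$ to a leaf of $\cB_x$.
\item For each pair of distinct points $x,x'$ that lie in a common box, a \emph{cross path} of length
\[
c(x,x')=2R-a\big(2K+1-\Sigma(x,x')\big)
\]
joins a leaf of $\cB_x$ to a leaf of $\cB_{x'}$. Here $\Sigma(x,x')\leq2K$, so $1.9R\leq c(x,x')\leq2R$.
\end{itemize}

This defines $H$, and the degree conditions hold. We have $K=O(k_T)$ and $\log|X|=O_b(k_T^2)$. So $D$, $p$ and $\log|V(H)|$ are $O_b(k_T^3)$, and $R=O_b(k_T^4)$. Every vertex is within distance $3R$ of the root of $\cT$, which bounds the diameter.

The following claim lets us reroute a path towards $o_x$ so that it leads to $o_y$.

\begin{claim}\label{cl:exchange}
Let $w\in V(\cT)$, let $\lambda$ be a leaf below $u(P)$ with label $x$, and let $y$ be linked to $x$. Suppose that none of the following holds.
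\begin{enumerate}
\item[(E1)] For some $i$, the vertex $w$ is below $u(P_1,\dots,P_i)$ and $y_i\notin P_i$.
\item[(E2)] The vertex $w$ is below $u(P)$, $y\in P$ and $\rk_P(x)\leq\rk_P(y)$.
\item[(E3)] The vertex $w$ is below a vertex $u$ with $S(u)=\{x\}$.
\end{enumerate}
Then some leaf $\lambda'$ with label $y$ satisfies
$d_\cT(w,\lambda')+\hgt(\lambda')\leq d_\cT(w,\lambda)+\hgt(\lambda)+1$.
\end{claim}
\begin{proof}
First suppose that $y\in P$. Then $\hgt_P(y)\leq\hgt_P(x)+1$, so it suffices to find a leaf below $u(P)$ with label $y$ that is no further from $w$ than $\lambda$ is. If $w$ is not below $u(P)$, then all leaves below $u(P)$ are equally far from $w$. Otherwise, let $u$ be the lowest common ancestor of $w$ and $\lambda$. Since (E2) and (E3) fail, \eqref{eq:closed} gives $y\in S(u)$, and we take a leaf below $u$ with label $y$.

Now suppose that $y\notin P$, and let $i$ be least with $y_i\notin P_i$. By (c), $x_i$ has level $k_i$ in $P_i$, so $\hgt(\lambda)\geq k_i$. Define a box $P'$ by keeping $P'_j=P_j$ for $j<i$ and, for $j\geq i$, choosing a piece $P'_j$ in which $y_j$ has level $0$. Let $\lambda'$ be a leaf below $u(P')$ with label $y$. As $k_j\leq k_i/2$ for $j<i$, we have $\hgt(\lambda')\leq k_i/2$. Since (E1) fails, the path in $\cT$ from $w$ to $\lambda$ passes through $u(P_1,\dots,P_i)$. This vertex has the same depth as $u(P'_1,\dots,P'_i)$ and is within distance $k_i/2$ of it. Hence
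\[
d_\cT(w,\lambda')+\hgt(\lambda')\leq d_\cT(w,\lambda)+k_i\leq d_\cT(w,\lambda)+\hgt(\lambda).\qedhere
\]
\end{proof}

Fix $y$ and let $x$ be a step from $y$. Say that $w$ \emph{detects} the step if $d_H(w,o_x)\leq d_H(w,o_y)-2$.

\begin{claim}\label{cl:top}
A vertex $w$ of $\cT$ detects the step with probability at most $3\varepsilon$.
\end{claim}
\begin{proof}
We have $d_H(w,o_x)\leq2D+R+k_T+p<2R$. So a shortest path from $w$ to $o_x$ uses exactly one long path, and has length $d_\cT(w,\lambda)+\hgt(\lambda)+R+p$ for some leaf $\lambda$ with label $x$. By Claim~\ref{cl:exchange}, $w$ can detect the step only if one of (E1)--(E3) holds.

The pieces, the box and the singleton that can occur in these conditions are determined by $w$. Condition (E1) requires a step into one of at most $T$ fixed pieces, one per coordinate, from outside. By (d), this has probability at most $\sum_ib^{-3k_i}\leq\varepsilon$. Conditions (E2) and (E3) imply events of the form (R2) and (R3), respectively.
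\end{proof}

\begin{claim}\label{cl:bottom}
A vertex $w$ of a bottom tree $\cB_{x^0}$ detects the step with probability at most $3\varepsilon$.
\end{claim}
\begin{proof}
Let $z\in X\setminus\{x^0\}$. Going through $\cT$ gives $d_H(w,o_z)\leq2(R+k_T+D)+3p<2.9R$. So the long paths used by a shortest path from $w$ to $o_z$ are either one cross path or two down paths. In the second case its length is at least $2R+p$. It follows that, if $z$ and $x^0$ lie in a common box, then
\begin{equation}\label{eq:cross}
c(x^0,z)+p\leq d_H(w,o_z)\leq c(x^0,z)+3p .
\end{equation}

If $y=x^0$, then $d_H(w,o_y)\leq p$ and $w$ detects no step, so assume $y\neq x^0$. We exclude the events (R1) and (R3). If $y$ and $x^0$ lie in a common box, we also exclude the event $\Sigma(x^0,x)\leq\Sigma(x^0,y)$, which is of the form (R2). It remains to show that $w$ detects no other step.

Suppose that $x$ and $x^0$ lie in a common box. As (R1) fails, $y$ lies in this box too, and so $\Sigma(x^0,y)<\Sigma(x^0,x)$. Then $c(x^0,y)\leq c(x^0,x)-2p-1$, and \eqref{eq:cross} gives $d_H(w,o_y)<d_H(w,o_x)$.

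Otherwise, a shortest path from $w$ to $o_x$ enters $\cT$ at a leaf $\lambda_0$ with label $x^0$ and leaves it at a leaf $\lambda$ with label $x$. Apply Claim~\ref{cl:exchange} with $\lambda_0$ in the role of $w$. Condition (E1) would imply (R1). Conditions (E2) and (E3) would put $x$ and $x^0$ in a common box. Hence we can reroute the path from $\lambda_0$ onwards, and $d_H(w,o_y)\leq d_H(w,o_x)+1$.
\end{proof}

Finally, let $w$ be an internal vertex of a long path. A shortest path from $w$ to $o_x$ passes through one of the two ends of the long path. If $w$ detects the step, then so does that end. By Claims~\ref{cl:top} and~\ref{cl:bottom}, this has probability at most $6\varepsilon$.
\end{proof}

\subsection{Hiding an edge}

\lowerbound*

\begin{proof}
Let $b$ be the largest power of two with $b^{120}<\Delta$, and let $T=\lfloor\frac15\log\log n\rfloor$. Take $H$ from Lemma~\ref{lem:core}. Since $k_T^4=o(\log n)$, for large $n$ the graph $H$ has at most $\sqrt n$ vertices and diameter at most $\log n$.

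Let $h=2\lceil\log n\rceil$, and let $q$ be the largest integer with $|X|2^q(h+2)\leq n/2$. Hang from each $o_x$ a complete binary tree of depth $q$. The resulting graph, which we call the \emph{core}, has diameter at most $3\log n\leq2h$. To each leaf of the new tree at $o_x$, attach a pendant path on $h$ new vertices, and call the end of this path a \emph{copy} of $x$. The total number of copies is
\[
N=|X|2^q\geq\frac{n}{4(h+2)} .
\]
Attach one more pendant path to some $o_x$ to bring the number of vertices to $n$, and call the result $G$.

Choose $y\in X$ uniformly, let $x$ be a step from $y$, and let $\bar y$ and $\bar x$ be independent uniform copies of $y$ and $x$. Then $\bar y$ is a uniform copy, and $(\bar x,\bar y)$ has the same distribution as $(\bar y,\bar x)$ because the walk is symmetric. The pair $\bar x\bar y$ is a non-edge of $G$. Both $G$ and $G+\bar x\bar y$ have maximum degree at most $\Delta$. For every vertex $u$ of $G$ and every value of $\bar y$, we have
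\begin{equation}\label{eq:copies}
\mathbb P\big[d_G(u,\bar x)\leq d_G(u,\bar y)-2\ \big|\ \bar y\,\big]\leq7\varepsilon .
\end{equation}
Indeed, for $u\in V(H)$ this follows from Lemma~\ref{lem:core}, since $d_G(u,\bar x)=d_H(u,o_x)+q+h$. Any other $u$ hangs from some $o_{x^0}$. If $x\neq x^0$, then the event in \eqref{eq:copies} for $u$ implies the same event for $o_{x^0}$, and $x=x^0$ has probability at most $\varepsilon$.

Fix a query $(u,v)$. Its answer differs between $G$ and $G+\bar x\bar y$ only if
\begin{equation}\label{eq:detect}
d_G(u,\bar x)+1+d_G(\bar y,v)<d_G(u,v),
\end{equation}
or if the same holds with $\bar x$ and $\bar y$ exchanged. Let $u'$ and $v'$ be the vertices of the core nearest to $u$ and $v$. If $u$ is not on the pendant path of $\bar x$ and $v$ is not on that of $\bar y$, then the left side of \eqref{eq:detect} exceeds $d_G(u,u')+2h+d_G(v',v)\geq d_G(u,v)$. So \eqref{eq:detect} requires $u$ or $v$ to lie on the corresponding pendant path.

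The vertex $v$ lies on the pendant path of $\bar y$ with probability at most $1/N$. By the triangle inequality, \eqref{eq:detect} implies $d_G(u,\bar x)\leq d_G(u,\bar y)-2$. By \eqref{eq:copies}, this case therefore has probability at most $7\varepsilon/N$. The case of $u$ and $\bar x$ is symmetric. Allowing for the exchange of $\bar x$ and $\bar y$, each query distinguishes $G$ from $G+\bar x\bar y$ with probability at most $28\varepsilon/N$.

Any set of queries that reconstructs $G$ distinguishes it from all the graphs $G+\bar x\bar y$. So every run of every algorithm on $G$ makes at least
\[
\frac{N}{28\varepsilon}=\Omega\Big(\frac n{\log n}\Big)\Big(\frac b4\Big)^{T/2}=\Omega_b\Big(n(\log n)^{(\log b-2)/10-1}\Big)
\]
queries. As $\log b\geq\frac1{120}\log\Delta-1$, the exponent of $\log n$ is at least $\frac1{1200}\log\Delta-1.3$. This exceeds $\frac1{2000}\log\Delta$ for large $\Delta$.
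\end{proof}

\paragraph{Related models}
The proof uses a single graph $G$, so the same bound holds for \emph{verifying} a given graph. It also holds when the oracle returns a shortest path, since a shortest path in $G$ remains a valid answer whenever the new edge leaves the distance unchanged. For both of these problems, $n^{1+o(1)}$ queries suffice when $\Delta$ is fixed \cite{KMZ18}.

\section{Open problems}\label{sec:open}

For large fixed $\Delta$, the optimal number of queries per vertex lies between $(\log n)^{\Omega(\log\Delta)}$ and $n^{O(1/\log\log n)}$. The main remaining question is which end is closer to the truth.

\begin{problem}
Is there, for every $\Delta$, a constant $C(\Delta)$ such that $n(\log n)^{C(\Delta)}$ queries suffice for large $n$?
\end{problem}

In our algorithm, the bottleneck is the factor $n^{1/t}$ in \eqref{eq:stop}. It is needed only when balls grow rapidly at many consecutive scales. In our lower bound, the number of factors of the walk is limited by the doubling of the $k_i$, and the bound improves on $n\log n$ only for large $\Delta$.

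\begin{problem}
Are $\omega(n\log n)$ queries needed for graphs of maximum degree $3$?
\end{problem}

Finally, our algorithm makes its predictions by going through all consistent graphs.

\begin{problem}
Can graphs of bounded degree be reconstructed with $n^{1+o(1)}$ queries in polynomial time?
\end{problem}

\end{document}
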